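# Nonlinear stability and instability of gaseous stars, including the marginal ones

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give criteria for the nonlinear stability and instability of non-rotating barotropic stars. No symmetry or smoothness of the flow is assumed. We work in a class of solutions that contains the finite-energy weak solutions and in which we prove existence. The criteria cover the marginal stars at critical points of the mass, which the known nonlinear theory for general pressure laws excludes. For analytic pressure laws, a star is stable if and only if it is a strict local minimizer of the energy. Without analyticity, we replace the uniqueness hypothesis in Rein's stability theorem by a necessary and sufficient condition. Finally, we construct a smooth pressure law satisfying Rein's assumptions which has a continuum of global minimizers of equal mass, all unstable.

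## 1. Introduction

### 1.1 Setting

The Euler–Poisson system for the density $\rho$ and momentum $q=\rho u$ on $\mathbb R^3$ is
$$\partial_t\rho+\operatorname{div}q=0,\qquad \partial_tq+\operatorname{div}\frac{q\otimes q}{\rho}+\nabla P(\rho)=-\rho\nabla V_\rho,\qquad V_\rho=-|x|^{-1}*\rho .$$
Throughout we assume:

**(P)** $P\in C^2((0,\infty))$, $P(0+)=0$, $P'>0$ and $\rho|P''|\le C_PP'$. For some $\gamma_0>1$ and $\gamma_1\in(6/5,2)$, we have $P'\asymp\rho^{\gamma_0-1}$ on $(0,1]$ and $P'\ge c\rho^{\gamma_1-1}$ on $[1,\infty)$.

This covers all polytropes $P=c\rho^\gamma$ with $\gamma>6/5$, and the white dwarf law. Define $\Phi$ by $\Phi''=P'/\rho$ and $\Phi(0)=\Phi'(0)=0$. Let $g=(\Phi')^{-1}$, extended by $0$ to negative arguments. Put
$$\|\sigma\|_c^2=\frac1{4\pi}\|\nabla V_\sigma\|_2^2,\qquad K=\int\frac{|q|^2}{2\rho},\qquad H(\rho,q)=K+\int\Phi(\rho)-\tfrac12\|\rho\|_c^2 .$$
A *state* is a pair $(\rho,q)$ with $\rho\ge0$, $0<\int\rho<\infty$ and $K+\int\Phi(\rho)<\infty$.

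Let $y_\mu$ be the radial solution of $\Delta y=-4\pi g(y)$ with $y(0)=\Phi'(\mu)$. If it vanishes at a finite radius $R(\mu)$, then $\rho_\mu=g(y_\mu)$ is the *star* of central density $\mu$. If $M(\mu)$ is its mass and $V_\mu$ its potential, then
$$y_\mu=E(\mu)-V_\mu,\qquad E=-M/R .$$

Fix a star $\rho_*=\rho_{\mu_*}$. A subscript $*$ refers to this star. Put
$$d_\mu(\rho)=\int\big[\Phi(\rho)-\Phi(\rho_\mu)-y_\mu(\rho-\rho_\mu)\big]\ge0 .$$
We use Rein's distance $D$, and also a weaker distance:
$$D(\rho,q)=K+\inf_{\zeta\in\mathbb R^3}\Big[d_*(\rho(\cdot+\zeta))+\tfrac12\|\rho(\cdot+\zeta)-\rho_*\|_c^2\Big],\qquad \operatorname{dist}(\rho)=\inf_\zeta\|\rho(\cdot+\zeta)-\rho_*\|_c .$$
The second variation of the energy is
$$Q(\sigma)=\|\sigma\|_{\mathcal X}^2-\|\sigma\|_c^2\quad\text{on}\quad \mathcal X=L^2\big(\{|x|<R_*\},\,\Phi''(\rho_*)dx\big).$$
Let $k$ be its Morse index on $\{\int\sigma=0\}$.

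### 1.2 Previous results

* Rein [R] proved that global minimizers of $H$ at fixed mass exist when $P$ has exponents above $4/3$. He proved that a minimizer is stable if it is unique up to translations, or isolated (given continuity of the solution in time). The result is conditional on the existence of solutions. He asked whether uniqueness and isolatedness can be dropped, as Schaeffer [S] had done for the Vlasov–Poisson system. See [LS, CCCY] for extensions of this variational approach.
* Lin and Zeng [LZ] showed that $k$ is the number of growing modes and that it can be read off the mass–radius curve.
* Lin, Wang and Zhu [LWZ] proved nonlinear stability if $k=0$ **and $M'(\mu_*)\ne0$**. For non-radial perturbations they assume that a global weak solution exists and that its distance to the star is continuous in time. For radial perturbations their result is unconditional for a class of pressure laws.
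* Nonlinear instability of polytropes with $6/5<\gamma\le4/3$ is proved in [DLYY, J, CCL]. For general $P$, Lin and Wu [LW] proved instability if $k\ge1$ **and $M'(\mu_*)\neq0$**. Their result is conditional on the existence of sufficiently regular radial solutions.

### 1.3 Solutions

Let $S(F)=\frac1{4\pi}(F\otimes F-\frac12|F|^2\mathrm{Id})$, so that $\operatorname{div}S(\nabla V_\rho)=\rho\nabla V_\rho$. Put
$$\mathbb T=\frac{q\otimes q}\rho+P(\rho)\mathrm{Id}+S(\nabla V_\rho),\qquad \Lambda=\max(2,3C_P).$$

**Definition.** A *solution* on a time interval starting at $0$ is a family of states, continuous in $t$ in the sense of distributions, with the following properties. The quantity $K+\int\Phi(\rho)$ is locally bounded, the mass is constant, $H(t)\le H(0)$, and $\partial_t\rho+\operatorname{div}q=0$. For all $t_1<t_2$ and all compactly supported Lipschitz fields $\varphi(t,x)$,
$$\Big|\Big[\int q\cdot\varphi\Big]_{t_1}^{t_2}-\int_{t_1}^{t_2}\!\!\int(q\cdot\partial_t\varphi+\mathbb T:\nabla\varphi)\Big|\le\Lambda\|\nabla\varphi\|_\infty\int_{t_1}^{t_2}(H(0)-H(t))\,dt. \tag{1}$$
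Here $\|\nabla\varphi\|_\infty$ is the supremum of the operator norm over $(t,x)$.

This is a variant of the energy-variational solutions of Eiter and Lasarzik [EL]. Every finite-energy weak solution with $H(t)\le H(0)$ is a solution, after modification on a null set of times, because the left side of (1) vanishes. This includes the radial weak solutions of [CHLWW]. Conversely, a solution that conserves energy is a weak solution.

**Proposition 0.** *For every initial state and every $N>\|\rho(0)\|_c^2$ there is a solution, either on $[0,\infty)$, or on some $[0,T]$ with $\|\rho(T)\|_c^2=N$.*

We call $\rho_*$ *stable* if for each $\varepsilon>0$ there is $\delta>0$ such that every solution with $D(0)<\delta$ has $D(t)<\varepsilon$ throughout its interval of definition. The perturbation may change the mass. For a stable star, Proposition 0 gives global solutions for all nearby data.

We call $\rho_*$ *strongly unstable* if there are $\varepsilon_0>0$ and a radial Lipschitz field $\xi$ with the following property. For every small $\delta>0$ there is $T_\delta<\infty$ such that **no** solution with data $(\rho_*,\delta\rho_*\xi)$ satisfies $\operatorname{dist}(\rho(t))<\varepsilon_0$ on all of $[0,T_\delta]$. By Proposition 0, some solution then actually reaches distance $\varepsilon_0$, so the star is not stable.

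### 1.4 New results

Define the reduced energy
$$e(\mu)=\int_{\mu_*}^{\mu}E'(\nu)\,(M_*-M(\nu))\,d\nu .$$
It depends only on the mass–radius curve.

**Theorem A.** *Assume (P).*

* **(a)** *If $k\ge1$, then $\rho_*$ is strongly unstable, with $T_\delta=\lambda^{-1}\log(1/\delta)$. Here $\lambda$ is the largest linear growth rate.*
* **(b)** *If $k=0$ and $M'(\mu_*)\ne0$, then $\rho_*$ is stable, and $D(t)\le CD(0)$ when $D(0)$ is small.*
* **(c)** *Let $k=0$ and $M'(\mu_*)=0$. Then $R'(\mu_*)\neq0$, and:*
  * **(c1)** *If $e$ takes positive values arbitrarily close to $\mu_*$ on both sides, then $\rho_*$ is stable.*
  * **(c2)** *If $R'(\mu_*)M'(\mu)\ge0$ on a one-sided neighbourhood of $\mu_*$, then $\rho_*$ is strongly unstable, with $T_\delta=C/\delta$.*

Call $\rho_*$ a *local minimizer* if $H(\rho,0)\ge H_*$ for all $\rho$ of mass $M_*$ with $\operatorname{dist}(\rho)$ small. Call it *strict* if equality holds only for translates of $\rho_*$.

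**Theorem B.** *Assume (P).*

1. *A local minimizer, in particular a global one, is strongly unstable if $M$ is constant on a one-sided neighbourhood of $\mu_*$. Otherwise it is stable.*
2. *Suppose $M$ is monotone on a left and on a right neighbourhood of $\mu_*$. This holds if $P$ is real analytic near $\mu_*$. Then $\rho_*$ is stable if it is a strict local minimizer, and strongly unstable otherwise. If $M$ has a local extremum at $\mu_*$, then $\rho_*$ is strongly unstable.*

In particular, for analytic $P$ a star of maximal mass is unstable even when it has no growing mode.

**Theorem C.** *There is a law $P\in C^\infty((0,\infty))$ satisfying (P), with $P'\asymp\rho^{\gamma-1}$ on $(0,\infty)$ for some $\gamma>4/3$, which has the following property. For some mass $M_*$ and some $\mu_1<\mu_2$, the global minimizers of mass $M_*$ are exactly the translates of $\rho_\mu$, $\mu\in[\mu_1,\mu_2]$. Each of them is strongly unstable.*

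This law satisfies Rein's hypotheses, so the answer to his question is negative in our solution class. For energy-conserving solutions, his conclusion could hold for this law only because every such solution with our data breaks down before it escapes.

**Scope.** Part (b) is essentially the theorem of [LWZ], here without the continuity assumption, with a linear bound for non-radial perturbations, and with existence in our class. Parts (a) and (c) for general $P$, and Theorems B and C, are the main new results. We need $P\in C^2$ with the bounds in (P), whereas the conditional results of [R, LWZ, LW] use $P\in C^1$. We do not claim that the solutions of Proposition 0 are weak solutions. A star is left undecided only if $k=0$, it is not a local minimizer, and $M'$ changes sign infinitely often near $\mu_*$.

**Method.** We test the momentum equation with a displacement field, extended into the vacuum so that the error in the linearized force is bounded by the relative energy. This gives closed differential inequalities for finitely many moments, however rough the solution is. The modulation and the momentum functional are in the tradition of [GSS] and, for degenerate solitary waves, [CP]. The use of Legendre duality in Section 3 comes from [LWZ].

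## 2. Stars and displacement fields

From now on $\mu$ is close to $\mu_*$, $r=|x|$, and $B=\{r<R_*+1\}$. We identify a radial field with its radial component. With $n=1/(\gamma_0-1)$, (P) gives
$$g\asymp y^n,\quad g'\asymp y^{n-1}\ \ (0<y\le1),\qquad g'\le Cy^4\ \ (y\ge1),\qquad \rho^{\gamma_1}\le C(\rho+\Phi(\rho)). \tag{2}$$
Also, the functions $C_P\Phi\pm P$ are convex and nonnegative.

For a radial Lipschitz field $\xi$, put $\eta=-\operatorname{div}(\rho_\mu\xi)$. Then $\nabla V_\eta=-4\pi\rho_\mu\xi$, and $V_\eta=0$ outside the star. Define
$$L_\mu\xi=P'(\rho_\mu)\operatorname{div}\xi+\xi\cdot\nabla y_\mu-V_\eta=\begin{cases}-\Phi''(\rho_\mu)\eta-V_\eta,&r<R(\mu),\\ \xi\,\partial_ry_\mu,&r>R(\mu).\end{cases}$$

**Lemma 1.** *The functions $M,R,E$ are $C^2$. They are analytic near $\mu_*$ if $P$ is. The map $\mu\mapsto\rho_\mu\in L^1$ is $C^1$, and $M'$, $R'$ have no common zero. There are radial fields $\xi_\mu(x)$, Lipschitz in $(\mu,x)$ and supported in a fixed ball, such that*
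$$-\operatorname{div}(\rho_\mu\xi_\mu)=\partial_\mu\rho_\mu-\frac{M'}M\rho_\mu,\qquad L_\mu\xi_\mu=-E'+\frac{M'}M\big(P'(\rho_\mu)+V_\mu\big)\ \text{ on }B. \tag{3}$$

*Proof.* The equation $y(r)=\Phi'(\mu)-4\pi\int_0^rs(1-s/r)g(y(s))\,ds$ gives $C^2$ dependence on $\mu$ on compact subsets of $\{y>0\}$. If $P$ is analytic near $\mu_*$, it gives analytic dependence for small $r$.

Away from the centre, use $y$ as the independent variable. With $m$ the enclosed mass,
$$\partial_yr=-r^2/m,\qquad \partial_ym=-4\pi g(y)r^4/m. \tag{4}$$
The right sides are continuous in $y$ and analytic in $(r,m)$. Hence $r(\mu,y)$ and $m(\mu,y)$ keep their regularity in $\mu$ across $y=0$, and $r_\mu,r_y$ are $C^1$. This proves the claims on the regularity of $M,R,E$.

The function $z_\mu=\partial_\mu y_\mu$ is continuous and bounded. Near the surface $|y_\mu|\asymp|r-R(\mu)|$. By (2), $\partial_\mu\rho_\mu=g'(y_\mu)z_\mu$ is therefore continuous in $L^1$, and $V_{\partial_\mu\rho_\mu}=E'-z_\mu$. If $M'=R'=0$, uniqueness for the linearization of (4) gives $r_\mu\equiv0$, hence $z_\mu\equiv0$. This contradicts $z_\mu(0)=\Phi''(\mu)>0$.

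Inside the star, let $\xi_\mu$ be the $\mu$-velocity of the sphere enclosing a fixed fraction of the mass:
$$4\pi r^2\rho_\mu\xi_\mu=-M\,\partial_\mu(m/M)\big|_{r\text{ fixed}}.$$
Outside put $\xi_\mu=-z_\mu/\partial_ry_\mu=r_\mu$, and cut off beyond $B$. Then (3) follows by substitution.

The Lipschitz property is clear away from the surface. Near it, $1-m/M=\int_0^yg(s)w(\mu,s)\,ds$ with $w=4\pi r^4/(mM)$. Hence
$$\xi_\mu=r_\mu-\frac{r_y}{w}\,I,\qquad I(\mu,y)=\frac{\mathbf 1_{y>0}}{g(y)}\int_0^yg(s)\,\partial_\mu w(\mu,s)\,ds .$$
We have $I=O(|y|)$, and $\partial_\mu I$ is bounded. So is $\partial_yI$, since $g'g^{-2}\int_0^yg$ is bounded by (2). ∎

Let $\|f\|_g^2=\int_{r<R_*}g'(y_*)f^2$, and let $L^2_g$ be the corresponding space. Its dual under $\int\sigma f$ is $\mathcal X$. The trace inequality $\int_{|x|=r}f^2\le Cr\|\nabla f\|_2^2$, the integrability of $g'(y_*)$ in $r$, and Rellich's theorem show that $\dot H^1\to L^2_g$ is compact. So $\|\cdot\|_c^2$ is a compact form on $\mathcal X$.

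Fix $b\in C_c^\infty(\mathbb R^3;\mathbb R^3)$ with $b(x)=x$ on $B$.

**Lemma 2.** *There are $J\ge0$, numbers $\kappa_1\ge\dots\ge\kappa_J\ge0$ of which exactly $k$ are positive, and compactly supported radial functions $a_j$ with $\xi_j=\nabla a_j$ Lipschitz, such that*
$$\int\rho_*\xi_i\cdot\xi_j=\delta_{ij},\qquad L_*\xi_j=\kappa_ja_j+\text{const}\ \text{ on }B, \tag{5}$$
$$Q(\sigma)>0\quad\text{if }0\neq\sigma\in\mathcal X,\ \int\sigma=0,\ \int\sigma b=0,\ \int\sigma a_j=0\ \ (j\le J). \tag{6}$$
*In case (b), $J=0$. In case (c), $J=1$ and $\xi_1$ is a multiple of $\xi_{\mu_*}$.*

*Proof. Non-radial part* (the Antonov–Lebovitz theorem). On spherical harmonics of degree $l$, the Coulomb form has the positive kernel $\frac{4\pi}{2l+1}r_<^l/r_>^{l+1}$, which decreases strictly in $l$. Since $\partial_i\rho_*=-g'(y_*)V_{\partial_i\rho_*}$, the positive function $-\partial_r\rho_*$ is an eigenfunction with eigenvalue $1$ for $l=1$. By Perron–Frobenius this eigenvalue is the largest and is simple. Thus $Q\ge0$ on the degrees $l\ge1$, with null space spanned by the $\partial_i\rho_*$. The condition $\int\sigma b=0$ removes this null space.

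*Radial part.* For radial $\eta\in\mathcal X$ of mean zero, put
$$m_\eta(r)=\int_{|x|<r}\eta,\qquad \xi[\eta]=-\frac{m_\eta}{4\pi r^2\rho_*},\qquad \mathcal N(\eta)=\int\rho_*|\xi[\eta]|^2 .$$
Cauchy–Schwarz gives $m_\eta^2\le Cr^3\rho_*\|\eta\|_{\mathcal X}^2$. By dominated convergence, $\mathcal N$ is a compact positive definite form. Also $\|\eta\|_c^2\le4\pi\mu_*\mathcal N(\eta)$, so $Q+4\pi\mu_*\mathcal N$ is an equivalent inner product.

The spectral theorem gives a complete $\mathcal N$-orthonormal system $\eta_j$ with $Q(\eta_j,\cdot)=-\kappa_j\mathcal N(\eta_j,\cdot)$ and $\kappa_j\downarrow-\infty$. These are the radial modes, and $\lambda=\sqrt{\kappa_1}$ when $k\geq1$. Keep those with $\kappa_j\ge0$ and set $\xi_j=\xi[\eta_j]$. If $\nabla a_j=\xi_j$, then $\int\eta a_j=\mathcal N(\eta,\eta_j)$. This gives (6).

*Regularity.* Drop the index $j$ and put $w=\Phi''(\rho_*)\eta$. The eigenvalue equation says $(w+V_\eta)'=-\kappa\xi$. Thus
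$$w'=(4\pi\rho_*-\kappa)\xi,\qquad r^2\rho_*\xi=\int_r^{R_*}g'(y_*)\,w\,s^2ds .$$
Near $0$ we have $\xi=O(r^{-1/2})$. So $w$ and $\eta$ are bounded there, and $\xi$ is Lipschitz there.

Near $R_*$ we have $|\xi|\le C(R_*-r)^{-\beta}$ for a non-integer $\beta\in[n/2,n+1)$. As long as $\beta>1$, the two equations improve $\beta$ to $\beta-1$. Once $\beta<1$, they show that $w$ and $\xi$ are bounded and that $w$ is Lipschitz. With the Lipschitz function $F=r^2w/\partial_ry_*$, integration by parts gives
$$r^2\xi=-F-\rho_*^{-1}\int_r^{R_*}\rho_*F'\,ds .$$
By (2) the last term is Lipschitz and vanishes at $R_*$. So $\xi$ is Lipschitz, and $\xi\partial_ry_*=-w$ at $R_*$.

Extend $\xi$ continuously by solving $(\xi\partial_ry_*)'=\kappa\xi$ for $r>R_*$, and cut off beyond $B$. Put $a=-\int_r^\infty\xi$. Then $L_*\xi$ is continuous across $R_*$ and has radial derivative $\kappa\xi$ on $B$. This is (5).

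*Zero eigenvalue.* We have $\kappa=0$ exactly when $w+V_\eta$ is constant. Then $w$ is a regular radial solution of $\Delta w+4\pi g'(y_*)w=0$, hence a multiple of $z_*$. So $\eta$ is a multiple of $\partial_\mu\rho_\mu|_{\mu_*}$. Conversely, this function makes $w+V_\eta$ constant, and it has mean zero exactly when $M'(\mu_*)=0$. In that case (3) lets us take $\xi$ to be a multiple of $\xi_{\mu_*}$. ∎

## 3. The energy near a star

Since $\frac{d}{d\mu}H(\rho_\mu,0)=EM'$, we have $e(\mu)=H(\rho_\mu,0)+E(\mu)(M_*-M(\mu))-H_*$. Expanding the potential energy gives, for every state and with $\sigma=\rho-\rho_\mu$,
$$H(\rho,q)-H_*=e(\mu)+E(\mu)\Big(\int\rho-M_*\Big)+K+d_\mu(\rho)-\tfrac12\|\sigma\|_c^2. \tag{7}$$
Moreover,
$$d_\mu(\rho)=\int\big[\Phi(\rho)-\Phi(\rho_\mu)-\Phi'(\rho_\mu)\sigma\big]+\int_{r>R(\mu)}|y_\mu|\,\rho. \tag{8}$$

**Lemma 3.** *If $|\mu-\mu_*|$ and $d_\mu(\rho)$ are small, then*
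$$\|\sigma\|_1^2+\|\sigma\|_c^2\le Cd_\mu(\rho), \tag{9}$$
$$d_\mu(\rho)-\tfrac12\|\sigma\|_c^2\ge c\,d_\mu(\rho)-C\Big[\Big(\int\sigma\Big)^2+\Big|\int\sigma b\Big|^2+\sum_{j\le J}\Big(\int\sigma a_j\Big)^2\Big]. \tag{10}$$

*Proof.* Let $\Psi(y)=\int_0^yg$ be the Legendre transform of $\Phi$, and put $\Theta(y,t)=\Psi(y+t)-\Psi(y)-g(y)t$. Young's inequality $\rho(y_\mu+f)\le\Phi(\rho)+\Psi(y_\mu+f)$ gives
$$\int\sigma f\le d_\mu(\rho)+\int\Theta(y_\mu,f). \tag{11}$$

*Step 1.* Let $\mu_i\to\mu_*$ and $\varepsilon_i\to0+$, and let $f_i$ be bounded in $L^\infty+\dot H^1$. We claim that
$$\varepsilon_i^{-2}\int\Theta(y_{\mu_i},\varepsilon_if_i)-\tfrac12\|f_i\|_g^2\to0. \tag{12}$$
For bounded $y\ne0$, (2) gives
$$0\le\Theta(y,t)\le t\,(g(y+t)-g(y))\le C(1+|y|^{n-1})t^2+Ct^6 .$$
We split space into three regions.

* Outside $B$ we have $y_{\mu_i}\le-c$, so the integrand vanishes unless $\varepsilon_if_i\ge c$. Where this holds, the $\dot H^1$ part of $f_i$ dominates and $\Theta\le C\varepsilon_i^6f_i^6$. The contribution is $O(\varepsilon_i^4)$.
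* The layer $|r-R_*|<\tau$ contributes at most $C(\tau+\tau^n)+o(1)$ to each term, by the trace inequality.
* On the rest of $B$, the set $\{|f_i|\le\varepsilon_i^{-1/2}\}$ contributes $o(1)$ to the difference, by continuity of $g'$ away from $0$. Its complement contributes at most $C_\tau\varepsilon_i^2\int_Bf_i^6$.

Letting $\tau\to0$ proves (12).

*Step 2.* Let $\mu_i\to\mu_*$ and $0<\varepsilon_i^2=d_{\mu_i}(\rho_i)\to0$. Put $\sigma_i=(\rho_i-\rho_{\mu_i})/\varepsilon_i$. Apply (11) with $f=t\varepsilon_if_i$, use (12), and optimize in $t\in\mathbb R$. This gives
$$\limsup\Big|\int\sigma_if_i\Big|\le\sqrt2\,\limsup\|f_i\|_g \tag{13}$$
for every bounded sequence $f_i$ in $L^\infty+\dot H^1$. Hence $\sigma_i$ is bounded in $L^1$ and in $\|\cdot\|_c$. As the sequences were arbitrary, (9) follows.

Use a diagonal argument on a countable dense set of bounded functions in $L^2_g$. By (13) we get a subsequence and $\sigma_\infty\in\mathcal X$ with $\|\sigma_\infty\|_{\mathcal X}^2\le2$ such that $\int\sigma_if_i\to\int\sigma_\infty f$ whenever $f_i$ is bounded in $L^\infty+\dot H^1$ and $f_i\to f$ in $L^2_g$. In particular $V_{\sigma_i}\to V_{\sigma_\infty}$ weakly in $\dot H^1$, hence strongly in $L^2_g$. Therefore $\|\sigma_i\|_c\to\|\sigma_\infty\|_c$.

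If (10) is false, choose such a sequence violating it with $c=1/i$ and $C=i$. Then $\sigma_\infty$ satisfies the constraints in (6), and $\|\sigma_\infty\|_c^2\ge2\ge\|\sigma_\infty\|_{\mathcal X}^2$. So $\sigma_\infty\ne0$ and $Q(\sigma_\infty)\le0$, contradicting (6). ∎

## 4. Modulation and stability

Along a solution, $\|q\|_1^2\le2K\int\rho$, and the continuity equation gives
$$\int_{|x|>2r}\rho(t)\le\int_{|x|>r}\rho(0)+\frac Cr\int_0^t\|q\|_1 . \tag{14}$$
Because $\gamma_1>6/5$, a tight bounded subset of $L^1\cap L^{\gamma_1}$ is relatively compact for $\|\cdot\|_c$. Hence $t\mapsto\rho(t)$ is continuous for $\|\cdot\|_c$. We will not need continuity of $D(t)$.

Suppose $\operatorname{dist}(\rho)<\varepsilon_1$, with $\varepsilon_1$ small and fixed. We have $\int\rho_*\nabla b=M_*\mathrm{Id}$ and $\|\rho_*(\cdot+\zeta)-\rho_*\|_c\asymp\min(|\zeta|,1)$. So the implicit function theorem gives a centre $\zeta$, continuous in $\rho$, such that $(\tilde\rho,\tilde q)=(\rho,q)(\cdot+\zeta)$ satisfies
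$$\int\tilde\rho\,b=0,\qquad\|\tilde\rho-\rho_*\|_c\le C\operatorname{dist}(\rho).$$

In cases (a) and (b), put $\mu=\mu_*$. In case (c), define $\mu$ by $\int(\tilde\rho-\rho_\mu)a_1=0$. This is possible because $\partial_\mu\int\rho_\mu a_1=\int\rho_*\xi_{\mu_*}\cdot\xi_1\ne0$ at $\mu_*$. Then $\mu$ is continuous in $\rho$, and $|\mu-\mu_*|\le C\operatorname{dist}(\rho)$. Set
$$\sigma=\tilde\rho-\rho_\mu,\qquad X_j=\int\sigma a_j,\qquad \mathcal D(t)=K+d_\mu(\tilde\rho)+H(0)-H(t).$$
If $D(0)$ and $\varepsilon_1$ are small, then $\mathcal D$ is small by (7) and (9). So (7) and (10) give, while $\operatorname{dist}(\rho(t))<\varepsilon_1$,
$$c\mathcal D+e(\mu)\le H(0)-H_*-E(\mu)\Big(\int\rho-M_*\Big)+C\Big(\int\rho-M(\mu)\Big)^2+C\sum_{j\le J}X_j^2. \tag{15}$$
The last sum vanishes in cases (b) and (c).

**Proof of Theorem A(b).** By (7) and (9) at $t=0$, the right side of (15) is at most $CD(0)$. Thus $D(t)\le C\mathcal D(t)\le CD(0)$ while $\operatorname{dist}<\varepsilon_1$. Since $\operatorname{dist}$ is continuous in $t$ and $\operatorname{dist}^2\le2D$, this holds for all $t$. ∎

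In case (c), Lemma 1 gives $E'(\mu_*)=M_*R'(\mu_*)/R_*^2\ne0$. Therefore
$$|e'|\asymp|M-M_*|,\qquad e=o(|\mu-\mu_*|^2).$$
If $M$ is monotone on one side of $\mu_*$, then $e'$ has one sign there. On that side,
$$(M-M_*)^2=2\int_{\mu_*}^\mu M'(M-M_*)=o(|e(\mu)|). \tag{16}$$

**Lemma 4.** *Let $f\in C^1$ satisfy $f(t)=o(t^2)$ as $t\downarrow0$, and let $f(t_i)>0$ for some $t_i\downarrow0$. Then for every $C>0$, the function $f-Cf'^2$ is positive at arbitrarily small $t>0$.*

*Proof.* Suppose $f\le Cf'^2$ on $(0,\tau)$. On the component of $\{f>0\}\cap(0,\tau)$ containing $t_i$, the derivative $f'$ has no zero. It is positive there, since $f$ vanishes at the left endpoint. So the component extends to $\tau$, and $\sqrt{f(t)}\ge(t-t_i)/(2\sqrt C)$ on $(t_i,\tau)$. Letting $i\to\infty$ contradicts $f=o(t^2)$. ∎

**Proof of Theorem A(c1).** By (15), there is a fixed $C_1$ with
$$c\mathcal D+e(\mu)-C_1e'(\mu)^2\le C\sqrt{D(0)} .$$
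By Lemma 4 there are $\mu_-<\mu_*<\mu_+$, arbitrarily close to $\mu_*$, at which $e-C_1e'^2>0$. If $D(0)$ is small enough, the continuous function $\mu(t)$ starts in $(\mu_-,\mu_+)$ and cannot reach either endpoint. Hence
$$c\mathcal D\le C\sqrt{D(0)}+\max_{[\mu_-,\mu_+]}(|e|+C_1e'^2).$$
Also $|d_\mu(\tilde\rho)-d_*(\tilde\rho)|\le C|\mu-\mu_*|$, and $\|\rho_\mu-\rho_*\|_c\to0$ as $\mu\to\mu_*$. Choosing first $\mu_\pm$ and then $D(0)$, we make $D(t)$ as small as we wish while $\operatorname{dist}<\varepsilon_1$. Continuity of $\operatorname{dist}$ completes the proof. ∎

## 5. Instability

The next lemma is the key estimate.

**Lemma 5.** *Let $D(0)$ be small. While $\operatorname{dist}(\rho(t))<\varepsilon_1$, the functions $\zeta(t)$, $\mu(t)$ and the moments below are Lipschitz. For a.e. $t$,*
$$\frac d{dt}\int\tilde\rho\,a_j=\int\tilde q\cdot\xi_j+O(\mathcal D),\qquad \frac d{dt}\int\tilde q\cdot\xi=\int\sigma\,L_\mu\xi+O(\mathcal D), \tag{17}$$
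*where $\xi$ is $\xi_j$ or $\xi_{\mu(t)}$. Changing $L_\mu\xi$ by a bounded function supported outside $B$ only changes the error term.*

*Proof.* By the continuity equation, $\int\rho(t)\,b(\cdot-\zeta)$ has $t$-derivative $O(\sqrt K)$ for fixed $\zeta$. Its $\zeta$-derivative is close to $-M_*\mathrm{Id}$. Hence $\zeta(t)$ is Lipschitz and $|\dot\zeta|\le C\sqrt K$. In the same way $|\dot\mu|\le C\sqrt K$.

In the first identity the error is $-\dot\zeta\cdot\int\tilde\rho\,\xi_j$. By symmetry this equals $-\dot\zeta\cdot\int\sigma\xi_j$, which is $O(\mathcal D)$ by (9).

For the second identity, use (1) with $\varphi=\xi(x-\zeta(t))$. Since $|\partial_t\varphi|\le C\sqrt K$, the terms containing $q\cdot\partial_t\varphi$ and $q\otimes q/\rho$ are $O(K)$. The right side of (1) contributes $O(H(0)-H(t))$.

Now expand the pressure and gravity terms about $\rho_\mu$. The terms of order zero cancel because $\rho_\mu$ is an equilibrium. Convexity of $C_P\Phi\pm P$ and (8) give
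$$\int|P(\tilde\rho)-P(\rho_\mu)-P'(\rho_\mu)\sigma|\le C_Pd_\mu(\tilde\rho).$$
The quadratic part of $\int S:\nabla\xi$ is $O(\|\sigma\|_c^2)=O(\mathcal D)$. Its linear part is
$$-\int\sigma\,\xi\cdot\nabla V_\mu-\int\rho_\mu\xi\cdot\nabla V_\sigma=\int\sigma(\xi\cdot\nabla y_\mu-V_\eta),\qquad\eta=-\operatorname{div}(\rho_\mu\xi).$$
This proves (17). The last assertion holds because $\int_{B^c}\tilde\rho\le Cd_\mu(\tilde\rho)$ by (8). ∎

In both proofs below the initial data are $(\rho_*,\delta\rho_*\xi_1)$. Thus the mass is $M_*$ and $H(0)-H_*=\delta^2/2$. We consider any solution on $[0,T_\delta]$ with $\operatorname{dist}<\varepsilon_1$ throughout. It suffices to show that $\operatorname{dist}$ reaches a positive value independent of $\delta$.

**Proof of Theorem A(a).** Put $p_j=\int\tilde q\cdot\xi_j$ and $A^2=\sum_{j\le J}(p_j^2+\lambda^2X_j^2)$. Here $\int\sigma=0$, so (5), (15) and (17) give
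$$\dot X_j=p_j+O(\mathcal D),\qquad\dot p_j=\kappa_jX_j+O(\mathcal D),\qquad\mathcal D\le C(\delta^2+A^2).$$
Since $0\le\kappa_j\le\lambda^2$, we get $\dot A\le\lambda A+C(\delta^2+A^2)$, with $A(0)=\delta$.

Fix a small $\theta\in(0,1)$ and define $T<T_\delta$ by $\delta e^{\lambda T}=\theta$. A continuity argument gives $A\le2\delta e^{\lambda t}$ on $[0,T]$. The functions $Y_\pm=p_1\pm\lambda X_1$ then satisfy
$$\dot Y_\pm=\pm\lambda Y_\pm+O(\delta^2e^{2\lambda t}),\qquad Y_\pm(0)=\delta .$$
Hence $2\lambda X_1(T)=\theta-\delta^2/\theta+O(\theta^2)\ge\theta/2$ for small $\delta$. Since $|X_1|\le C\|\sigma\|_c$, we obtain $\operatorname{dist}(\rho(T))\ge c\theta$. ∎

**Proof of Theorem A(c2).** Replace the parameter $\mu$ by a multiple $s$ of $\mu-\mu_*$. Choose it so that the given side is $s>0$ and so that $\xi^s=\frac{d\mu}{ds}\xi_\mu$ satisfies $\int\rho_*|\xi^0|^2=1$. We may take $\xi_1=\xi^0$. Primes now denote $s$-derivatives.

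On a small interval $[0,s_1]$ we have $E'\neq0$ and $E'M'\ge0$. So $M$ is monotone and $e'\le0$ there. Thus
$$G(s)=\delta^2/2-e(s)$$
is nondecreasing on $[0,s_1]$. Choose $s_\delta\in(0,s_1)$ such that $|e|+(M-M_*)^2\le\delta^2/4$ on $[-s_\delta,0]$. By (15) and (16), $\mathcal D\le CG(s)$ whenever $s\in[-s_\delta,s_1]$. The constants here and below do not depend on small $s_1$ and $\delta$.

Put $p=\int\tilde q\cdot\xi^s$. We have $\int\tilde\rho a_1=\int\rho_\mu a_1$ and $\int\sigma=M_*-M(s)$. So (3), (9) and (17) give
$$(1+o(1))\,\dot s=p+O(|s|\sqrt G+G),\qquad \dot p=-e'(s)+O(|M'(s)|\sqrt G+G), \tag{18}$$
where $o(1)$ refers to $s\to0$.

Initially $s=0$ and $p=\delta=\sqrt{2G}$. Consider the maximal time interval on which $p>\sqrt G$ and $-s_\delta<s<s_1$. For small $s_1$ and $\delta$, (18) gives $3/4\le\dot s/p\le4/3$ there. So $s$ increases, $\dot s>\delta/2$, and
$$\frac{d(p^2)}{ds}\ge\tfrac32|e'|-C\big(|M'|\sqrt G+G\big).$$
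Integrate, using that $G$ and $M$ are monotone:
$$p^2\ge\delta^2+\tfrac32|e|-C|M-M_*|\sqrt G-CsG .$$
The first two terms sum to at least $\frac32G$. By (16), the two error terms sum to at most $\frac14G$ if $s_1$ is small, independently of $\delta$.

Hence $p^2\ge\frac54G$, and the condition $p>\sqrt G$ cannot fail. Therefore $s$ reaches $s_1$ before the time $T_\delta=2s_1/\delta$. At that moment $\operatorname{dist}(\rho)\ge cs_1$. ∎

## 6. Proof of Theorem B

**Part 1.** A local minimizer has $k=0$. Indeed, $H(\rho_*+t\sigma,0)-H_*=t^2Q(\sigma)/2+o(t^2)$ for bounded mean-zero $\sigma$ with compact support in $\{r<R_*\}$. Such $\sigma$ are dense among the mean-zero elements of $\mathcal X$.

If $M'(\mu_*)\ne0$, apply (b). Otherwise insert $\rho=(M_*/M(\mu))\rho_\mu$ in (7). Since $d_\mu(\rho)\le C(M-M_*)^2$, we get $0\le e+Ce'^2$ near $\mu_*$. Lemma 4, applied to $-e$, shows that $e\ge0$ near $\mu_*$.

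So either (c1) applies, or $e\equiv0$ on a one-sided neighbourhood. The latter is equivalent to $M\equiv M_*$ there, and then (c2) applies.

**Part 2.** For analytic $P$ the monotonicity follows from Lemma 1. If $M$ is constant on one side, then so is $H(\rho_\mu,0)$, and $\rho_*$ is not a strict minimizer. By Part 1, strict local minimizers are therefore stable.

Conversely, suppose $\rho_*$ is not strongly unstable. Then $k=0$. If $M'(\mu_*)=0$, then (c2) fails on both sides. By monotonicity, $R'(\mu_*)M'\le0$ near $\mu_*$ and $M(\mu)\ne M_*$ for $\mu\ne\mu_*$. Thus $e(\mu)>0$ for $\mu\ne\mu_*$.

Let $\rho$ have mass $M_*$, small $\operatorname{dist}(\rho)$, and $H(\rho,0)\le H_*$. The derivation of (15) applies to the single state $(\rho,0)$. Using (16) in case (c), it gives $c\,d_\mu(\tilde\rho)+e(\mu)/2\le0$. In both cases (b) and (c) we conclude $\mu=\mu_*$ and $\tilde\rho=\rho_*$. So $\rho_*$ is a strict local minimizer.

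Finally, at an extremum of $M$ we have $M'\ge0$ on one side and $M'\le0$ on the other. So (a) or (c2) applies. ∎

## 7. Proof of Proposition 0

Take a smooth bounded function $\chi$ on $[0,\infty)$ with $0\le\chi'\le1$ and $\chi(s)=s$ for $s\le N$. Define $H_\chi$ by replacing $\|\rho\|_c^2$ in $H$ with $\chi(\|\rho\|_c^2)$. Define $\mathbb T_\chi$ by multiplying $S$ in $\mathbb T$ by $\chi'(\|\rho\|_c^2)$. We construct a global solution of this modified problem. Stopping it when the continuous function $\|\rho(t)\|_c^2$ first equals $N$ proves the proposition.

*Galerkin approximation.* Choose increasing finite-dimensional spaces $\mathcal Y_i\subset C_c^\infty(\mathbb R^3;\mathbb R^3)$ whose union is $C^1$-dense in $C^1_c$. Mollify the data with Gaussians of width $1/i$. Then $\rho_i(0)$ is smooth and positive, and $K$ and $\int\Phi$ do not increase, by Jensen's inequality. Let $u_i(0)$ be the $L^2(\rho_i(0)dx)$-projection of the resulting velocity onto $\mathcal Y_i$. For $u_i(t)\in\mathcal Y_i$ and $q_i=\rho_iu_i$, solve
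$$\partial_t\rho_i+\operatorname{div}q_i=0,\qquad\frac d{dt}\int q_i\cdot\varphi=\int\mathbb T_\chi:\nabla\varphi-\frac1i\int u_i\cdot\varphi\quad(\varphi\in\mathcal Y_i).$$

Given $u_i\in C([0,T];\mathcal Y_i)$, characteristics give a smooth positive $\rho_i$ that changes only in a fixed compact set. It depends on $u_i$ in a locally Lipschitz way, with constant $O(T)$. The Gram matrix of $\mathcal Y_i$ in $L^2(\rho_idx)$ is invertible. So the contraction principle gives a local solution. Testing with $u_i$ yields
$$H_\chi(\rho_i,q_i)(t)+\frac1i\int_0^t\|u_i\|_2^2=H_\chi(\rho_i,q_i)(0)\le H(0)+o(1).$$
Since $\chi$ is bounded, $K+\int\Phi$ is bounded uniformly in $i$ and $t$. All norms on $\mathcal Y_i$ are equivalent, so on bounded time intervals $\rho_i$ stays smooth and locally bounded below. The bound on $K$ then bounds $u_i$, and the solution is global.

*The limit.* The $\rho_i$ are bounded in $L^1\cap L^{\gamma_1}$, and the $q_i$ in $L^1\cap L^{2\gamma_1/(\gamma_1+1)}$. The equations give equicontinuity in $t$ against a dense set of test functions. So a subsequence converges weakly, for every $t$, to a weakly continuous pair $(\rho,q)$. This pair has the given data and solves the continuity equation.

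By (14), the mass is conserved and $\rho_i(t)\to\rho(t)$ in $\|\cdot\|_c$. Thus all gravitational terms converge, and $H_\chi(t)\le H(0)$ by lower semicontinuity.

Let $\varphi$ be a finite sum of products of $C^1$ functions of $t$ with elements of $\bigcup\mathcal Y_i$. By the choice of $\Lambda$, the function
$$(\rho,q)\mapsto\frac{q\otimes q}\rho:\nabla\varphi+P(\rho)\operatorname{div}\varphi+\Lambda\|\nabla\varphi\|_\infty\Big(\frac{|q|^2}{2\rho}+\Phi(\rho)\Big)$$
is convex and nonnegative. The friction term is $O(i^{-1/2})$, so the approximations satisfy
$$\Big[\int q_i\cdot\varphi\Big]_{t_1}^{t_2}\ge\int_{t_1}^{t_2}\Big[\int(q_i\cdot\partial_t\varphi+\mathbb T_\chi:\nabla\varphi)+\Lambda\|\nabla\varphi\|_\infty\big(H_\chi(\rho_i,q_i)-H(0)\big)\Big]dt-o(1).$$
Weak lower semicontinuity and Fatou's lemma pass this inequality to the limit. Using $\pm\varphi$ gives (1) for the modified problem. Density extends it to $C^1_c$ fields, and mollification to Lipschitz fields. ∎

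## 8. Proof of Theorem C

The notation in this section is independent of Sections 2–7. We look for
$$g(y)=y^n(1+f(\log y)),$$
with $n$ near $3$ and $f$ small and periodic. We will prescribe the slope $d\log M/d\log R^2$ of the mass–radius curve by the inverse function theorem.

Write the star with $y(0)=h=e^\tau$ as $y(r)=h\,\theta(h^{(n-1)/2}r)$, and put $u=1-\theta\in[0,1]$. Then $\Delta\theta=-4\pi G_\tau(u)$, where
$$G_\tau(u)=(1-u)^n\big(1+f(\tau+\log(1-u))\big).$$
Let $x(u)$ be the squared radius and $m(u)$ the enclosed mass for $\theta$. With $G=G_\tau$,
$$x'=2x^{3/2}/m,\qquad m'=4\pi Gx^2/m,\qquad R^2=h^{1-n}x(1),\qquad M=h^{(3-n)/2}m(1). \tag{19}$$

### Step 1. The profile is holomorphic in $G$

Let $G\in C^1([0,1];\mathbb C)$ be near $G^\circ=(1-u)^3$. Put $v=x'$, $x=uX$ and $m=Ux^{3/2}$. The solution regular at the centre is characterized by $vU=2$, where
$$X(u)=\int_0^1v(su)\,ds,\qquad U(u)=2\pi X(u)^{-3/2}\int_0^1s^{1/2}(GX^{1/2}v)(su)\,ds .$$
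For $G=G^\circ$, the Lane–Emden function of index $3$, which has finite radius, gives a smooth positive solution $v^\circ$. The map $(v,G)\mapsto vU$ is holomorphic near $(v^\circ,G^\circ)$ in $C^1$.

Integration by parts gives $U=\frac{4\pi}3\big(G-x^{-3/2}\int_0^uG'x^{3/2}\big)$. So at $(v^\circ,G^\circ)$, with $\delta x=\int_0^u\delta v$,
$$D_vU[\delta v]=-2\pi X^{-3/2}\int_0^1s^{1/2}(G'X^{1/2}\delta x)(su)\,ds+2\pi X^{-5/2}\delta x\int_0^1s^{3/2}(G'X^{3/2})(su)\,ds .$$
This is a compact operator on $C^1$, and its value at $u$ is bounded by $C\int_0^u|\delta v|$. Thus $\delta v\mapsto U\delta v+vD_vU[\delta v]$ is Fredholm of index zero, and it is injective by Gronwall's inequality. By the implicit function theorem, $v,X,U\in C^1$ depend holomorphically on $G$ near $G^\circ$. For real $G$ they are real and positive.

### Step 2. The slope functional

The variation $Z=(\delta x/x,\delta m/m)$ in (19) solves $uZ'=AZ+\mathbf b\,\delta G$, where
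$$A=\begin{pmatrix}p_1/2&-p_1\\2p_2&-2p_2\end{pmatrix},\qquad p_1=\frac vX,\qquad p_2=\frac{4\pi G}{XU^2},\qquad\mathbf b=\Big(0,\frac{4\pi}{XU^2}\Big).$$
These coefficients are $C^1$. For every $G$ we have $p_1(0)=1$ and $p_2(0)=3/2$. Hence $A_0=A(0)+\mathrm{Id}$ has eigenvalues $0$ and $-1/2$, with kernel spanned by $Y_0=(1,3/2)$. Put $\hat A=(A-A(0))/u$, which is continuous.

The matrix $(u/w)^{A_0}$ is bounded for $0<w\le u\le1$. By Gronwall's inequality, so is the propagator from $w$ to $u$ of
$$uY'=(A+\mathrm{Id})Y .$$
The unique solution with $Y(0)=Y_0$ is given by the Volterra equation
$$Y(u)=Y_0+\int_0^u(u/w)^{A_0}\hat A(w)Y(w)\,dw .$$
It is Lipschitz in $u$ and holomorphic in $G$.

Let $G=G_\tau$, with $n$ real and $f$ real and smooth. Differentiate the logarithms of the unscaled squared radius and enclosed mass with respect to $\tau$, at fixed $y$. This gives a solution of $uZ'=AZ$. Since $\partial_\tau u=1-u$ at fixed $y$, it has the form $Y_0/u+O(1)$. So it equals $Y/u$, and
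$$Y(1)=\Big(\frac{d\log R^2}{d\tau},\frac{d\log M}{d\tau}\Big). \tag{20}$$
For $f=0$ this is $(1-n,(3-n)/2)$. Therefore
$$\mathcal R(G)=Y_2(1)/Y_1(1)$$
is holomorphic near $G^\circ$, and $\mathcal R((1-u)^n)=\frac{3-n}{2(1-n)}$.

### Step 3. $\mathcal R$ gains half a derivative

Let $\Gamma(u)=\int_0^u\delta G$. We claim that, uniformly for $G$ near $G^\circ$,
$$|D\mathcal R(G)[\delta G]|\le C\Big(|\Gamma(1)|+\int_0^1u^{-3/2}|\Gamma|\,du\Big). \tag{21}$$

Let $Z$ be the bounded variation from Step 1. The function $\hat Z=uZ-\mathbf b\Gamma$ vanishes at $0$ and solves
$$\hat Z'=(A+\mathrm{Id})(\hat Z+\mathbf b\Gamma)/u-\mathbf b'\Gamma .$$
So $|\hat Z(u)|\le C\int_0^u|\Gamma(w)|\,dw/w$. By Fubini, $\int_0^1u^{-1/2}|Z|\le C\int_0^1u^{-3/2}|\Gamma|$.

The bounded function $\Omega=\det(Y,\delta Y)$ satisfies
$$u\Omega'=(-\tfrac12+u\operatorname{tr}\hat A)\,\Omega+\det(Y,\delta A\,Y).$$
Hence
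$$Y_1(1)^2\,\delta\mathcal R=\Omega(1)=\int_0^1u^{-1/2}\exp\Big(\int_u^1\operatorname{tr}\hat A\Big)\det(Y,\delta A\,Y)\,du .$$
Here $\delta p_1=p_1(Z_1/2-Z_2)$ and $\delta p_2=2p_2(Z_1-Z_2)+\mathbf b_2\,\delta G$. The terms containing $Z$ have just been estimated. In the remaining term, $\delta G$ is multiplied by $u^{-1/2}$ times a Lipschitz function. One integration by parts gives (21).

Put $\psi_{n,\nu}=(1-u)^{n+i\nu}$, for real $\nu$ and complex $n$ near $3$, and write $\langle\nu\rangle=1+|\nu|$. For $\delta G=\psi_{n,\nu}$ we have $|\Gamma|\le C\min(u,\langle\nu\rangle^{-1})$. Thus
$$|D\mathcal R(G)[\psi_{n,\nu}]|\le C\langle\nu\rangle^{-1/2},\qquad\|\psi_{n,\nu}\|_{C^1}\le C\langle\nu\rangle. \tag{22}$$

### Step 4. The gain is exactly half a derivative at $G^\circ$

Let $\theta$ now be the Lane–Emden solution of index $3$. The function $z=\theta+r\theta'$ solves $\Delta z+12\pi\theta_+^2z=0$ and equals $E=-M/R$ outside the star. The variation $\delta\theta$ caused by $\delta G=\psi_{3,\nu}$ solves the same equation with right side $-4\pi\theta_+^{3+i\nu}$. Outside the star it equals $\delta E+\delta M/r$. Green's identity and an integration by parts give
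$$\delta M=\frac1E\int_{\theta>0}z\,\theta^{3+i\nu}=\frac1E\,\frac{1+i\nu}{4+i\nu}\int_{\theta>0}\theta^{4+i\nu}.$$

Under the perturbation $f=e^{i\nu\tau}$, the star with parameter $\tau$ changes its mass by $e^{i\nu\tau}\delta M$ to first order. Apply (20) to real and imaginary parts. Since $Y(1)=(-2,0)$ at $G^\circ$,
$$\alpha(\nu):=D\mathcal R(G^\circ)[\psi_{3,\nu}]=-\frac{i\nu\,\delta M}{2M}.$$

Substituting $\theta=e^{-t}$ gives
$$\int_{\theta>0}\theta^{4+i\nu}=\int_0^\infty e^{-i\nu t}\,t^{1/2}w(t)\,dt,\qquad w=2\pi e^{-5t}(u/t)^{1/2}X^{1/2}v^\circ .$$
The function $w$ is smooth on $[0,\infty)$, decays exponentially with all derivatives, and has $w(0)>0$. By the standard endpoint asymptotics of Fourier integrals, the modulus of this integral is asymptotic to a positive multiple of $|\nu|^{-3/2}$. So we can fix $\omega>0$ with
$$|\alpha(\nu)|\asymp|\nu|^{-1/2}\qquad(|\nu|\ge\omega). \tag{23}$$

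### Step 5. Inversion

Let $\mathcal A^s$ be the space of functions $f=\sum_{j\in\mathbb Z}f_je^{ij\omega\tau}$ with norm $\sum\langle j\rangle^s|f_j|$. Let $\mathcal A_0^s$ be the subspace where $f_0=0$. Define
$$\mathcal F(n,f)(\tau)=\mathcal R(G_\tau),\qquad G_\tau=\psi_{n,0}+\sum_jf_je^{ij\omega\tau}\psi_{n,j\omega}.$$
The term of order $l\ge1$ in the Taylor series in $f$ is
$$\sum_{j_1,\dots,j_l}f_{j_1}\cdots f_{j_l}\,e^{i(j_1+\dots+j_l)\omega\tau}\,\frac1{l!}D^l\mathcal R(\psi_{n,0})[\psi_{n,j_1\omega},\dots,\psi_{n,j_l\omega}].$$

In each summand, say $|j_1|$ is the largest index. Apply Cauchy's estimates to $G\mapsto D\mathcal R(G)[\psi_{n,j_1\omega}]$. By (22), the multilinear factor, including $1/l!$, is at most $C^l\langle j_1\rangle^{-1/2}\langle j_2\rangle\cdots\langle j_l\rangle$. Also $\langle j_1+\dots+j_l\rangle\le l\langle j_1\rangle$. So the term of order $l$ has $\mathcal A^{3/2}$ norm at most $l^{3/2}C^l\|f\|_{\mathcal A^1}^l$.

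Thus $\mathcal F$ is holomorphic from a neighbourhood of $(3,0)$ in $\mathbb C\times\mathcal A^1_0$ to $\mathcal A^{3/2}$, and $\mathcal F(3,0)=0$. Its derivative there is
$$(\dot n,f)\mapsto\frac{\dot n}4+\sum_{j\ne0}\alpha(j\omega)f_je^{ij\omega\tau}.$$
By (23) this is an isomorphism. So $\mathcal F$ has a holomorphic local inverse.

### Step 6. Conclusion

Let $T=2\pi/\omega$. Choose a smooth $T$-periodic function $W\le0$, small in $\mathcal A^{3/2}$, whose zero set is $[0,T/2]+T\mathbb Z$. Put $(n,f)=\mathcal F^{-1}(W)$.

The map $\mathcal F$ commutes with complex conjugation, so $n$ and $f$ are real. It also commutes with translations, so $t\mapsto(n,f(\cdot+t))=\mathcal F^{-1}(W(\cdot+t))$ is smooth. Hence $f\in C^\infty$.

By Step 1, every $h>0$ gives a star. By (20), $d\log M/d\tau=Y_1(1)W(\tau)$, with $Y_1(1)$ close to $-2$. So $M$ is nondecreasing, and it takes a certain value $M_*$ exactly for $\tau\in[0,T/2]$. By (19) and periodicity, $M(\tau+T)=e^{(3-n)T/2}M(\tau)$. Since $M(\tau+T)>M(\tau)$, we get $n<3$.

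As $f$ is small in $C^1$, we have $g\asymp y^n$, $g'\asymp y^{n-1}$ and $|g''|\le Cy^{n-2}$ on $(0,\infty)$. Define $P$ by $P(g(y))=\int_0^yg$. Then $\Phi'=g^{-1}$, and
$$P'=g/g'\asymp\rho^{1/n},\qquad \rho P''/P'=1-gg''/g'^2=O(1).$$
So (P) holds, and $\gamma=1+1/n>4/3$.

For such a law, [R, Theorems 1 and 2] state that a global minimizer of mass $M_*$ exists. They also state that every minimizer is radial about some point, compactly supported, and of the form $g(E_0-V)$ with a constant $E_0$. So every minimizer is a translate of a star with $\tau\in[0,T/2]$.

All these stars have the same energy, since $\frac d{d\mu}H(\rho_\mu,0)=EM'=0$. Hence all of them are minimizers. By Theorem B(1), each is strongly unstable. ∎
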